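\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\dep}{\mathsf{depth}}
\newcommand{\ball}{\mathsf{ball}}
\newcommand{\capa}{\mathsf{cap}}
\newcommand{\up}{{\uparrow}}
\newcommand{\down}{{\downarrow}}
\newcommand{\FT}{\textsc{Freeze-Tag}}

\title{Approximating Freeze-Tag in General Metrics and in Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the freeze-tag problem one active robot must wake $n$ sleeping robots in a
metric space as quickly as possible, and every robot helps once it is awake.
Equivalently, one seeks a spanning binary tree of minimum depth. Since 2003 the
best ratio achievable in polynomial time has been $O(\sqrt{\log n})$, and nothing
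better was known even for tree metrics.

We give deterministic polynomial-time algorithms with ratio $O(\log\log n)$ in
general metrics and $O(1)$ in tree metrics. The same bounds hold for
degree-bounded spanning trees of minimum diameter. Both algorithms use
level-wise nets and a single flow computation to reduce the problem to a much
looser one, in which it suffices to wake $S^{\Omega(1)}$ robots when the optimum
wakes $S$. A constant ratio for general metrics in polynomial time remains open.
\end{abstract}

\tableofcontents

\section{Introduction}
Many tasks in scheduling, network design and robotics ask to spread something
through a population whose members pass it on once they have it. A clean metric
model of such tasks is the \emph{freeze-tag} problem \cite{ABFMS}. A swarm of $n$
robots sleeps at known positions, and one further robot is awake. Awake robots
move at unit speed and wake a sleeping robot by reaching it. The goal is to
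minimize the time at which the last robot wakes up.

We ask how well this time can be approximated when there is no low-dimensional
geometry to exploit. Picture, for instance, a fleet stored in depots of very
different sizes along a road network. The first robot may collect a few helpers
nearby, or it may travel to a large and distant depot. Every helper then faces the
same choice, at every distance scale, while competing with the others for the same
sleepers. This interaction between scales is the main difficulty, and it is
already present when the road network is a tree.

\paragraph*{Related work}
Arkin, Bender, Fekete, Mitchell and Skutella \cite{ABFMS} introduced the problem.
They observed that an $O(\log n)$-approximation is easy, and that a ratio below
$5/3$ is NP-hard. They also proved NP-hardness on weighted stars, and gave a
$14$-approximation for stars, a $2^{O(\sqrt{\log\log n})}$-approximation for
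ultrametrics, and an approximation scheme in fixed dimension. A constant ratio is
known for unweighted graphs with one robot on every vertex \cite{ABGHM}.
K\"onemann, Levin and Sinha \cite{KLS} obtained an
$O(\sqrt{\log_B n})$-approximation for the minimum-diameter spanning tree of
maximum degree $B$, and with it an $O(\sqrt{\log n})$-approximation for freeze-tag
in general metrics. This is also the bound recorded for weighted trees in
\cite{ABFMS}. To our knowledge neither bound has been improved. Recent work has
concentrated on normed spaces, variants, and exact algorithms
\cite{BCGH,Return}.

Our approach comes from the work of Dey, Rossi and Sidiropoulos on temporal
clustering \cite{DRS}. They compute a net on every level independently, show that
the optimal trajectories can be rerouted through the net points, and recover such
trajectories by a flow. We follow this plan with two changes. Our levels
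correspond to numbers of robots rather than to time steps, and the elements of our
nets are small wake-up trees rather than points. We also borrow from other
sources. Picking net elements greedily by radius goes back to Plesn\'ik
\cite{Plesnik}, and waking the cheapest targets first is the rule analyzed for
stars in \cite{ABFMS}. The search in Section~\ref{sec:trees} solves a special case
of the max-min degree arborescence problem of \cite{BCG}. No result from these
papers is needed in our proofs.

\subsection{Problem formulations}
Let $(X,d)$ be a metric space and let $P$ be a set of $n$ \emph{robots}, each with
a position in $X$. Several robots may share a position. A \emph{binary tree in}
$Y\subseteq P$ is a rooted tree $T$ whose nodes are distinct robots of $Y$, each
with at most two children. The length of an edge is the distance between its ends,
and the \emph{depth} of a node is the length of its path from the root $\rho(T)$.
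We write $\dep(T)$ for the largest depth of a node, and call the number of nodes
the \emph{size} of $T$. A node with $a$ children has $2-a$ \emph{free slots}, so a
binary tree of size $m$ has $m+1$ free slots.

\begin{definition}[\FT{} problem]
Given $P$ and a source $s\in X$, find a binary tree $T$ spanning $P$ that minimizes
the \emph{makespan} $d(s,\rho(T))+\dep(T)$. The minimum is denoted by $\OPT$.
\end{definition}

This is the formulation of \cite{ABFMS}: the children of $x$ are the robots woken
next by $x$ and by the robot that woke $x$. We speak of a \emph{tree metric} when
the positions are vertices of a given edge-weighted tree and $d$ is the path
distance.

\begin{definition}[\textsc{Degree-Bounded Diameter} problem]
Given $n$ points $V$ of a metric space and integers $B_v\ge 3$, find a spanning
tree of $V$ of minimum weighted diameter in which each $v$ has degree at most
$B_v$.
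\end{definition}

Our algorithms pass through the following relaxed task.

\begin{definition}[Grower]
For $Y\subseteq P$ and $1\le S\le |Y|$, let $r_S(Y)$ be the least depth of a binary
tree of size $S$ in $Y$. Let $\alpha\geq 1$, and let $c\ge1$ be an integer. An
\emph{$(\alpha,c)$-grower} is an algorithm that, given $Y$ and $S$, returns a binary
tree in $Y$ of size $\lfloor S^{1/c}\rfloor$ and depth at most $\alpha\, r_S(Y)$.
Here $\alpha$ may depend on $n$.
\end{definition}

\subsection{Our contribution}

\textbf{Freeze-tag.}
Our main result lowers both of the $O(\sqrt{\log n})$ bounds above.

\begin{theorem}\label{thm:main}
\FT{} has deterministic polynomial-time algorithms with the following ratios:
\begin{enumerate}[ref={\thetheorem.\arabic*},topsep=0pt,itemsep=0pt]
\item $O(\log\log n)$ in general metrics, \label{thm:general}
\item $O(1)$ in tree metrics, and in particular in ultrametrics. \label{thm:trees}
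\end{enumerate}
\end{theorem}

The two items are proved in Sections~\ref{sec:general} and~\ref{sec:trees}. The
second settles the approximability of tree metrics up to the value of the constant.
The first is an exponential improvement, but it falls short of a constant ratio,
and we do not resolve that question. The hidden constants are large, and we have
made no attempt to optimize them.

Both items rest on a reduction, proved in Section~\ref{sec:reduction}, which shows
that a polynomial loss in the number of robots costs only a constant factor in
time.

\begin{theorem}\label{thm:reduction}
Given an $(\alpha,c)$-grower, one can compute a solution to \FT{} of makespan
$O(c^3\alpha)\cdot\OPT$, using polynomial time and polynomially many calls to the
grower.
\end{theorem}

This slack allows us to discard most of an optimal tree, until all remaining paths
look alike (Section~\ref{sec:skeleton}). The resulting tree is regular enough to be
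tracked by nets in a general metric, and by dynamic programming in a tree metric.

\textbf{Degree-bounded trees.}
Section~\ref{sec:degree} transfers the bounds to the problem of \cite{KLS}, and
allows non-uniform degrees.

\begin{theorem}\label{thm:degree}
\textsc{Degree-Bounded Diameter} has a polynomial-time $O(\log\log n)$-approximation
in general metrics and a polynomial-time $O(1)$-approximation in tree metrics.
\end{theorem}

For a uniform bound $B$ in general metrics, this improves on \cite{KLS} whenever
$\log_B n=\omega((\log\log n)^2)$.

\textbf{Additional notation and preliminaries.}
Logarithms are binary, and $\ball(y,R)$ is the closed ball of radius $R$ around $y$.
Every robot is within distance $\OPT$ of $s$, so any two are within distance
$2\OPT$. By deleting leaves, a binary tree can be \emph{shrunk} to any smaller size
without changing its root or increasing its depth. A \emph{piece} of a binary tree
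is a connected set of its nodes. It is itself a binary tree, rooted at its topmost
node. We use the following standard fact.

\begin{lemma}\label{lem:partition}
For every integer $W\ge 1$, a binary tree of size at least $W$ can be partitioned
into pieces with sizes in $[W,3W)$.
\end{lemma}
\begin{proof}
While at least $W$ nodes remain, cut off the remaining subtree of a lowest node
whose remaining subtree has at least $W$ nodes. This piece has at most $2(W-1)+1$
nodes. Fewer than $W$ nodes are left at the end. If there are any, they form a piece
containing the root, which we merge with an adjacent piece.
\end{proof}

\section{Algorithms}

\subsection{Waking all robots: a reduction to growers}\label{sec:reduction}
This section proves Theorem~\ref{thm:reduction}. We use the grower to prepare
disjoint \emph{teams} of robots on several levels, and let a flow decide which
teams wake which. Put
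\[
\kappa=3c+2,\qquad z_0=2,\qquad z_1=24,\qquad z_{i+1}=z_i^{\kappa}\quad(i\ge1).
\]
Let $L$ be the largest $i\ge1$ with $z_{i+1}\le n$, or $L=0$ if there is none. In
both cases $n<z_{L+2}$.

\textbf{Algorithm.}
\begin{description}[topsep=0pt,itemsep=2pt]
\item[Step 1: Nets.] For $i=L,\dots,1$, let $Y_i$ be the set of robots that belong
to no team of level greater than $i$. Start with $Y=Y_i$. While $|Y|\ge z_i^{3c}$,
run the grower on $Y$ with $S=z_i^{3c}$, add the resulting tree of size $z_i^3$ to
the \emph{net} $N_i$, and remove its robots from $Y$. Then shrink each tree of $N_i$
to size $z_i$. The shrunk trees are the \emph{teams of level $i$}.

At the end, every robot that is in no team becomes a team of level $0$. The source
is regarded as the only team of level $L+1$, with root $s$, depth $0$ and one free
slot.

\item[Step 2: Flow.] Create a vertex for each team. Join each team $T$ of level
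$i\ge1$ to each team $T'$ of level $i-1$ by an arc of cost
\[
\omega(T,T')=\dep(T)+d(\rho(T),\rho(T'))+\dep(T').
\]
A team of level $i\in[1,L]$ has vertex capacity $z_{i+2}$, and a team of level $0$
can absorb one unit. Compute an integral minimum-cost flow of value
$\lceil n/2\rceil$ from the source to level $0$.

\item[Step 3: Linking.] Compute a shortest-path tree from the source, using only
arcs that carry flow. Keep its paths to the $\lceil n/4\rceil$ nearest teams of
level $0$, and link the teams on these paths into one binary tree by
Lemma~\ref{lem:link} below. Finally, twice in succession, attach one of the
remaining robots to each free slot, as long as any robots remain.
\end{description}

The teams are pairwise disjoint by construction. The first lemma is the covering
property that justifies the word net.

\begin{lemma}\label{lem:net}
Let $1\le i\le L$, and let $U$ be a binary tree of size $z_i^{3c}$ in $Y_i$. Then some
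tree of $N_i$ meets $U$ and has depth at most $\alpha\,\dep(U)$.
\end{lemma}
\begin{proof}
Fewer than $z_i^{3c}$ robots remain in $Y$ at the end, so some tree of $N_i$ meets
$U$. When the first such tree was computed, $U$ was contained in $Y$, and hence
$r_S(Y)\le\dep(U)$.
\end{proof}

We now reroute half of the optimal paths through the nets.

\begin{lemma}\label{lem:flow}
The network of Step 2 has a flow of value $\lceil n/2\rceil$ and cost at most
$7\alpha\lceil n/2\rceil\OPT$.
\end{lemma}
\begin{proof}
Let $T^*$ be an optimal solution. Applying Lemma~\ref{lem:partition} for
$i=L,\dots,1$, we obtain nested partitions of $T^*$ in which the \emph{$i$-pieces}
have sizes in $[z_{i+1},3z_{i+1})$. The $0$-pieces are the single robots. Let
$\Pi_i(x)$ be the $i$-piece containing the robot $x$.

For $i\ge1$, order the nodes of an $i$-piece by depth, with parents before children
in case of ties. The first $z_i^{3c}$ nodes form a binary tree with the same root,
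which we call the \emph{head} of the piece. Call $x$ \emph{regular} if for every
$i\in[1,L]$:
\begin{enumerate}[label=(\alph*),topsep=0pt,itemsep=0pt]
\item the root of $\Pi_{i-1}(x)$ is not in the head of $\Pi_i(x)$, and
\item $\Pi_{i-1}(x)$ contains no robot of a team of level $i$.
\end{enumerate}
Fix $i$, and note that every $(i-1)$-piece has fewer than $3z_i$ robots. There are
at most $n/z_i^{3c+2}$ $i$-pieces, so their heads contain at most $n/z_i^2$ robots.
There are at most $n/z_i^3$ teams of level $i$, so these too contain at most
$n/z_i^2$ robots. Each of (a) and (b) therefore fails for at most $3n/z_i$ robots.
Since $6\sum_{i\ge1}1/z_i<1/2$, at least $\lceil n/2\rceil$ robots are regular.

For each $i$-piece $\Pi\subseteq Y_i$ with $i\geq 1$, apply Lemma~\ref{lem:net} to its
head, and let $T(\Pi)$ be the team obtained from the resulting tree of $N_i$. Let $x$
be regular. By (b) and the nesting of the pieces, $\Pi_i(x)\subseteq Y_i$ for all
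$i\in[1,L]$, and $x$ is a team of level $0$. We send one unit along
$T_{L+1},T_L,\dots,T_0$, where $T_{L+1}$ is the source, $T_i=T(\Pi_i(x))$ for
$1\le i\le L$, and $T_0=\{x\}$. We do this for $\lceil n/2\rceil$ regular robots.

A tree of $N_i$ meets at most $z_i^3$ $i$-pieces. The flow through its team is thus
at most $z_i^3\cdot3z_{i+1}\le z_i^{\kappa+4}\le z_{i+2}$, so the capacities are
respected.

It remains to bound the cost of one path. Let $p_i$ be the root of $\Pi_i(x)$, and
let $p_{L+1}=s$. The optimal route from $s$ to $x$ visits $p_{L+1},p_L,\dots,p_0=x$ in
this order. Let $t_i$ be its length between $p_i$ and $p_{i-1}$, so that
$\sum_i t_i\le\OPT$. For $1\le i\le L$, condition (a) shows that the head of
$\Pi_i(x)$ has depth at most $t_i$. This head meets a tree of depth at most
$\alpha t_i$ with root $\rho(T_i)$. Hence
\[
\dep(T_i)\le\alpha t_i,\qquad d(p_i,\rho(T_i))\le(1+\alpha)t_i .
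\]
For $i=0$ and $i=L+1$ both left-hand sides are zero. Each team lies on at most two
arcs of the path. By the triangle inequality, the path costs at most
$\sum_i\bigl(t_i+2\alpha t_i+2(1+\alpha)t_i\bigr)\le7\alpha\OPT$.
\end{proof}

A team may have many more children than free slots. The next lemma lets the
children wake one another.

\begin{lemma}\label{lem:link}
Let $A$ be a subtree of the network rooted at the source, in which each team of
level $i$ has at most $z_{i+2}$ children. Let $\omega_A(T)$ be the cost of the path
from the source to $T$, and let $H=\kappa^3+1$. In polynomial time the teams of $A$
can be linked into a binary tree, attached to $s$, in which each robot of each team
$T$ is reached by time $(3H+1)\,\omega_A(T)$.
\end{lemma}
\begin{proof}
A team of level $i\in[1,L]$ has $z_i+1$ free slots. We reserve one for a child and
the other $z_i$ for siblings. A team of level $0$ has $z_0=2$ slots, both for
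siblings. The slot of the source is for a child.

Let $T$ have level $i\ge1$ and children $T_1,\dots,T_q$, sorted so that
$\omega_j=\omega(T,T_j)$ is non-decreasing. Attach $T_1$ to the child slot of $T$. For
$j\ge2$, attach $T_j$ to a sibling slot of $T_{j'}$, where
$j'=\lceil(j-1)/z_{i-1}\rceil<j$. The children then form a $z_{i-1}$-ary heap. We have
$q\le z_{i+2}\le z_{i-1}^{\kappa^3}$, where for $i=1$ we use $24\le 2^\kappa$. So every
path from the top of the heap contains at most $H$ teams.

Let $t(\cdot)$ be the time at which the root of a team is reached. Then
$t(T_1)\le t(T)+2\omega_1$, and for $j\ge2$
\[
t(T_j)\le t(T_{j'})+2\,\dep(T_{j'})+d(\rho(T_{j'}),\rho(T))+d(\rho(T),\rho(T_j))
\le t(T_{j'})+3\omega_j .
\]
Thus $t(T_j)\le t(T)+3H\omega_j$. By induction, $t(T)\le3H\omega_A(T)$ for every $T$.
The lemma follows since $\dep(T)\le\omega_A(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
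Decompose the flow of Step 2 into $\lceil n/2\rceil$ unit paths. They end at distinct
teams. By Lemma~\ref{lem:flow}, at least $\lceil n/4\rceil$ of them cost at most
$14\alpha\OPT$. Hence every team $T$ of the tree $A$ kept in Step 3 has
$\omega_A(T)\le14\alpha\OPT$.

The flow is integral, so the number of children of a team is at most the flow
through it. This is at most $z_{i+2}$ on level $i$, including the source because
$n<z_{L+2}$. By Lemma~\ref{lem:link}, at least $n/4$ robots are awake by time
$14(3H+1)\alpha\OPT$. Each of the two final rounds doubles the size of the tree or
exhausts the robots, and adds at most $2\OPT$ to its depth. All steps take polynomial
time, and $H=O(c^3)$.
\end{proof}

\subsection{Making all paths alike: uniform skeletons}\label{sec:skeleton}
Both of our growers have $c=2000$ and begin in the same way. Given $Y$ and $S$, put
\[
g=\lfloor(\log S)/66\rfloor,\qquad h=2g.
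\]
If $g<16$, then $\lfloor S^{1/c}\rfloor=1$ and we return a single robot. If
$r_S(Y)=0$, then $S$ robots share a position and we return a tree of depth $0$.

Otherwise, let $e$ be the length of the longest edge of a tree attaining $r_S(Y)$.
Then $e\le r_S(Y)\le ne$. So one of the positive values $2^jd(x,y)$, with $x,y\in Y$
and $0\le j\le\lceil\log n\rceil$, is a number $r$ with
\[
r_S(Y)\le r\le 2r_S(Y).
\]
We try all these values and keep the shallowest tree found. In the analysis, $r$
denotes a correct value. Since $S^{1/c}<2^{(g+1)/30}\le2^{g/16}$, it is enough to find
a binary tree of size at least $2^{g/16}$ and shrink it.

A \emph{skeleton} of arity $D$ and height $h$ is a complete $D$-ary tree with
\emph{layers} $0,\dots,h$ whose nodes are distinct robots. Its depth is defined as
for binary trees. Skeletons appear only in the analysis.

\begin{lemma}\label{lem:skeleton}
$Y$ contains a skeleton $K$ of arity $2^{31}$, height $h$ and depth at most $r$.
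\end{lemma}
\begin{proof}
Let $D=2^{31}$ and $M=3D$, so that $M^h\le2^{66g}\le S$. Take a binary tree of size $S$
and depth at most $r$, and regard it as a single $h$-piece. By
Lemma~\ref{lem:partition} there are nested partitions into $i$-pieces with sizes in
$[M^i,3M^i)$, for $i=h-1,\dots,1$. The $0$-pieces are the single nodes.

For $i\geq1$, an $i$-piece contains more than $M/3=D$ $(i-1)$-pieces. Select $D$ of them
that avoid its root, and recurse into these. The roots of the $h$-piece and of the
selected pieces are distinct, and they form a complete $D$-ary tree of height $h$.
Each of its edges leads from a node of the binary tree to a descendant. By the
triangle inequality its depth is at most $r$.
\end{proof}

\begin{lemma}\label{lem:uniform}
Label each edge of $K$ by a pair of non-negative integers, so that the entries on each
root-to-leaf path sum to at most $4h$. Then there are a non-empty union $K'$ of
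root-to-leaf paths of $K$, and $g$ \emph{branching layers} among $0,\dots,h-1$, such
that:
\begin{enumerate}[topsep=0pt,itemsep=0pt]
\item all root-to-leaf paths of $K'$ carry the same sequence of labels;
\item each inner node of $K'$ has $16$ children in $K'$ if it is on a branching layer,
and one child otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $\binom{6h}{2h}\le2^{6h}$ label sequences. Keep only the paths with
the most frequent one. At least $2^{25h}$ leaves survive.

Next, process the layers $i=h-1,\dots,0$. Inductively, all surviving nodes of layer
$i+1$ have the same number of leaves below them. Delete children so that each node of
layer $i$ has a number of children that is a power of two. This keeps at least half of
the leaves. Among the $32$ possible powers, let $d_i$ account for the most leaves, and
keep only the paths through nodes with $d_i$ children. In total the layer costs a
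factor of at most $64$. At the end, therefore, $\prod_i d_i\ge2^{19h}$.

Suppose that $g'$ layers have $d_i\ge16$. The others have $d_i\le8$, so
$31g'+3(h-g')\ge19h$, and $g'\ge4h/7\ge g$. Choose $g$ of these layers, keep $16$
children per node on them, and keep one child per node elsewhere.
\end{proof}

\subsection{General metrics: $O(\log\log n)$-approximation}\label{sec:general}
The grower for general metrics merges robots into larger and larger groups. The groups
of each rank form a net for the subtrees of one height in a skeleton. Put
\[
u=4r/g,\qquad R_j=4^ju,\qquad m_j=2^{4^j}-1,
\]
and let $J$ be the largest integer with $4^J\le g/2$. Since $g\ge16$, we have $J\ge1$
and $m_J\ge2^{g/8}-1\ge2^{g/16}$. Observe that $m_j+1=(m_{j-1}+1)^4$, and so
\[
q_j:=m_j/m_{j-1}=1+(m_{j-1}+1)+(m_{j-1}+1)^2+(m_{j-1}+1)^3 .
\]

\textbf{Algorithm.}
\begin{description}[topsep=0pt,itemsep=2pt]
\item[Step 1.] Make each robot of $Y$ a \emph{group of rank $0$}.
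\item[Step 2.] For $j=1,\dots,J$, repeat the following as long as possible. Find
$y\in Y$ and $q_j$ groups of rank $j-1$ that have not yet been merged and that all meet
$\ball(y,R_j)$. Merge them into a group of rank $j$.
\item[Step 3.] If there is a group of rank $J$, return the tree that
Lemma~\ref{lem:group} builds on it.
\end{description}
The groups of rank $j$ are pairwise disjoint, and each has $m_j$ robots.

\begin{lemma}\label{lem:group}
A group of rank $j$ has diameter at most $4R_j$. It is spanned by a binary tree of
depth at most $12jR_j$, which can be built in polynomial time.
\end{lemma}
\begin{proof}
Both claims are trivial for $j=0$. For $j\ge1$, the diameter is at most
$2R_j+2\cdot4R_{j-1}=4R_j$. The tree of each merged group has $m_{j-1}+1$ free slots. We
can therefore arrange the $q_j$ trees in four generations, filling every free slot of
one generation with a tree of the next. The depth is at most
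$4\cdot12(j-1)R_{j-1}+3\cdot4R_j=12jR_j$.
\end{proof}

\begin{lemma}\label{lem:exists}
The algorithm creates a group of rank $J$.
\end{lemma}
\begin{proof}
Label each edge $xy$ of $K$ by $(\lceil d(x,y)h/r\rceil,0)$. The labels on a path sum to
at most $2h$, so Lemma~\ref{lem:uniform} applies. The nodes of $K'$ on the branching
layers, together with its leaves, form a skeleton $Z$ of arity $16$ and height $g$. All
paths of $K'$ have the same labels. Hence there are $\delta_1,\dots,\delta_g\ge0$ with
$\sum_i\delta_i\le2r$, such that every edge of $Z$ entering layer $i$ has length at most
$\delta_i$.

We choose a layer as in the rising sun lemma of Riesz. Let $a\in\{0,\dots,g\}$ minimize
$\varphi(a)=\delta_1+\dots+\delta_a-ua$. Then $-ua\le\varphi(a)\le\varphi(g)\le-2r$, so
$a\ge g/2\geq 4^J$. By minimality,
\begin{equation}\label{eq:sun}
\delta_{a-\ell+1}+\dots+\delta_a\le u\ell\qquad\text{for all }1\le\ell\le a.
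\end{equation}
For $0\le j\le J$, a \emph{$j$-cone} consists of a node on layer $a-4^j$ of $Z$ and its
descendants down to layer $a$. By \eqref{eq:sun}, a $j$-cone lies in the ball of radius
$R_j$ around its top node.

We claim that every $j$-cone meets a group of rank $j$. This is clear for $j=0$. For
$j\ge1$, a $j$-cone contains $16^{3\cdot4^{j-1}}\ge m_j$ disjoint $(j-1)$-cones. By
induction each of these meets a group of rank $j-1$, and one such group meets at most
$m_{j-1}$ of them. So the $j$-cone meets at least $q_j$ groups of rank $j-1$. All of these
meet a common ball of radius $R_j$, so Step 2 cannot have left all of them unmerged. The
$j$-cone thus meets a group of rank $j$. Taking $j=J$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemmas~\ref{lem:group} and~\ref{lem:exists}, we find in polynomial time a binary tree
of size $m_J\ge2^{g/16}$ and depth at most
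\[
12J\cdot4^J\cdot 4r/g\le24Jr\le48J\,r_S(Y).
\]
As $J=O(\log\log n)$, this is an $(O(\log\log n),2000)$-grower.
Theorem~\ref{thm:reduction} completes the proof.
\end{proof}

\subsection{Tree metrics: $O(1)$-approximation}\label{sec:trees}
In a tree, robots that enter a branch must leave it through the same point. If all of
them follow one pattern of upward and downward moves, only their number matters. We
enumerate the patterns and solve each by dynamic programming.

\textbf{Rounding the tree.}
Fix $y\in Y$, root the underlying tree at the position of $y$, and discard the robots
farther than $r$ from $y$. In this section put $u=r/h$. Regard edges as line segments.
Consider the points at distances $0,u,2u,\dots$ from $y$ that lie on paths from $y$ to
robots. Under the ancestor relation they form a rooted tree $\mathbb U$ with at most
$n(h+1)$ nodes. Let $d_{\mathbb U}$ be the number of edges between two of its nodes. For a
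robot $x$, let $\hat x$ be the last node of $\mathbb U$ on the path from $y$ to $x$. Then
\begin{equation}\label{eq:round}
d_{\mathbb U}(\hat x,\hat x')\le d(x,x')/u+2,\qquad
d(x,x')\le u\,\bigl(d_{\mathbb U}(\hat x,\hat x')+2\bigr).
\end{equation}
The first inequality holds because $\hat x$ and $\hat x'$ have a common ancestor in
$\mathbb U$ less than $u$ above the lowest common ancestor of $x$ and $x'$. The second
holds because each robot is within $u$ of its rounded position, and adjacent nodes of
$\mathbb U$ are at distance $u$.

\textbf{An auxiliary token process.}
A word over $\{\up,\down,\bullet\}$ is \emph{balanced} if it has as many $\up$ as $\down$,
and no prefix has more $\up$ than $\down$. Tokens placed on a node of $\mathbb U$
\emph{execute} a balanced word letter by letter, all at the same time:
\begin{itemize}[topsep=0pt,itemsep=0pt]
\item on $\up$, each token moves to the parent of its node;
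\item on $\down$, each token moves to a child of its choice;
\item on $\bullet$, each token \emph{claims} a robot $x$ such that $\hat x$ is its current
node, and is then replaced by $16$ tokens at that node.
\end{itemize}
The robots claimed at one $\bullet$ must be distinct. A robot may be claimed again at a
later $\bullet$. Let $\capa(v,w)$, possibly infinite, be the largest number of tokens that
can execute $w$ from $v$. Any smaller number can do so as well.

\textbf{Algorithm.}
\begin{description}[topsep=0pt,itemsep=2pt]
\item[Step 1.] For each $y\in Y$, and each balanced word $w$ with exactly $g$ bullets and
at most $12g$ arrows, test whether one token can execute $w$ from the root of $\mathbb U$.
\item[Step 2.] If some test succeeds, compute such an execution and return the tree that
Lemma~\ref{lem:extract} extracts from it.
\end{description}

\begin{lemma}\label{lem:word}
Some test in Step 1 succeeds.
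\end{lemma}
\begin{proof}
Let $y$ be the root of the skeleton $K$. All nodes of $K$ are within distance $r$ of $y$.
Label each edge of $K$, from $x$ to its child $x'$, by the numbers of upward and downward
moves on the path from $\hat x$ to $\hat x'$ in $\mathbb U$. By \eqref{eq:round}, the labels
on a root-to-leaf path sum to at most $r/u+2h=3h$. Let $K'$ be given by
Lemma~\ref{lem:uniform}.

Read the common label sequence of $K'$ from the top. Write $\up^a\down^b$ for a label
$(a,b)$, preceded by $\bullet$ if its edge leaves a branching layer. Then append at most
$3h$ letters $\up$ to return to the root. The word is balanced, and it has $g$ bullets and
at most $6h=12g$ arrows. The tokens execute it by following the edges of $K'$, and claiming
at each bullet the nodes of the corresponding layer. These robots are distinct.
\end{proof}

\begin{lemma}\label{lem:dp}
All tests can be performed, and an execution can be computed, in polynomial time.
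\end{lemma}
\begin{proof}
There are at most $3^{13g+1}\le3S$ words. Each balanced word is built from the empty word
and $\bullet$ by concatenation and by the operation $w\mapsto\down w\up$. Tokens that
execute a balanced word from $v$ stay in the subtree of $v$ and finish at $v$. Claims at
different bullets do not interact, and neither do claims in disjoint subtrees. Writing
$b(w)$ for the number of bullets of $w$, we therefore have
\begin{align*}
\capa(v,\text{empty word})&=\infty, &
\capa(v,\down w\up)&=\textstyle\sum_{v'\text{ child of }v}\capa(v',w),\\
\capa(v,\bullet)&=|\{x:\hat x=v\}|, &
\capa(v,ww')&=\min\bigl\{\capa(v,w),\ \lfloor\capa(v,w')/16^{b(w)}\rfloor\bigr\}.
\end{align*}
For each word we evaluate these formulas along one parse, for all $v$. An execution from a
single token is recovered by backtracking. It involves at most $16^g\le S$ tokens at any
time.
\end{proof}

An execution may claim the same robot at several bullets. A greedy choice removes these
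repetitions.

\begin{lemma}\label{lem:extract}
From an execution found in Step 2 one can extract, in polynomial time, a binary tree in $Y$
of size at least $(3/2)^{g-1}$ and depth at most $7r$.
\end{lemma}
\begin{proof}
The claims form a complete $16$-ary tree with layers $0,\dots,g-1$. Each node is labeled by
a robot, and the labels within one layer are distinct. By \eqref{eq:round}, the labels along
any root-to-leaf path form a route of length at most $u(12g+2g)=7r$.

We select nodes layer by layer, starting with the root. A child of a selected node is
\emph{fresh} if its label has not been selected on an earlier layer. Each selected node
selects two of its fresh children, or all of them if there are fewer. The selected labels are
distinct, so they form a binary tree of depth at most $7r$.

Let $n_i$ be the number of nodes selected on layer $i$. We show that
$n_{i+1}\ge\frac32n_i$. If this holds for all smaller indices, then
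$n_0+\dots+n_i\le3n_i$. The $16n_i$ children have distinct labels, so at least $13n_i$ of
them are fresh. Each node selects at least one eighth of its fresh children. Hence
$n_{i+1}\ge\frac{13}{8}n_i\geq\frac32 n_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
For $g\ge16$ we have $(3/2)^{g-1}\ge2^{g/16}$. Lemmas~\ref{lem:word}, \ref{lem:dp}
and~\ref{lem:extract} thus give a polynomial-time $(14,2000)$-grower for tree metrics, and
Theorem~\ref{thm:reduction} applies.
\end{proof}

\subsection{Approximation algorithms for degree-bounded trees}\label{sec:degree}
We simulate a vertex of large degree by several robots at one position.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
We may assume that $n\ge3$ and $B_v\le n$ for all $v$. Let $\Delta^*$ be the optimal diameter.
Place $B_v-2$ robots, the \emph{copies} of $v$, at each $v\in V$, and put the source at any
point of $V$. There are at most $n^2$ robots.

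Root an optimal tree at a leaf, so that each $v$ has at most $B_v-1$ children. A path through
the copies of $v$ has length zero and $B_v-1$ free slots. Replacing each vertex by such a path
shows that $\OPT\le2\Delta^*$. By Theorem~\ref{thm:main}, it now suffices to turn a spanning
binary tree $T$ on the robots into a feasible tree on $V$ of depth at most $\dep(T)$. That tree
has diameter at most $2\,\dep(T)$.

Let $t(x)$ be the depth of $x$ in $T$. Order the robots by $t$, with parents before children in
case of ties. We delete, one at a time, every copy $v'$ of a point $v$ other than its first copy.
If $v'$ has a child, we attach that child to the parent of $v'$. If it has a second child, we
attach that one to the first copy of $v$.

Throughout, each edge from a parent $x$ to a child $x'$ goes forward in the order and satisfies
$t(x')\ge t(x)+d(x,x')$. The graph therefore remains a tree of depth at most $\dep(T)$. Only
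first copies gain children, and the first copy of $v$ gains at most one for each of the $B_v-3$
other copies. It ends with at most $B_v-1$ children, and so with degree at most $B_v$.
\end{proof}

\section{Conclusion}
Freeze-tag can be approximated in polynomial time within a constant in tree metrics, and within
$O(\log\log n)$ in general metrics. The best lower bound for general metrics is still $5/3$. By
Theorem~\ref{thm:reduction}, a constant ratio there would follow from a polynomial-time
$(O(1),O(1))$-grower. Our general grower falls short because each of its $O(\log\log n)$ ranks
pays for travel across a whole group, whereas an optimal solution may cover all these scales in
one movement. The token process avoids this loss, but it needs every branch to have a single
entry point. Graphs of bounded treewidth and planar graphs are natural next cases.

\end{document}
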